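\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{Bifurcating overhanging water waves in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
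\maketitle

\begin{abstract}
Crapper's explicit capillary waves show that a two-dimensional steady water wave can overhang. We prove that truly three-dimensional waves can overhang too. For any gravity, any positive surface tension and any finite or infinite depth, we construct doubly periodic irrotational steady waves whose free surface is not a graph and is not invariant in any direction. We also obtain such waves whose surface touches itself. They bifurcate from two-dimensional waves of large amplitude at a critical width. We expand in Fourier series in the transverse variable, show that the linearization at a Crapper wave of any amplitude has exactly one negative eigenvalue, and follow this eigenvalue as the transverse frequency grows. A Lyapunov--Schmidt reduction then produces the waves.
\end{abstract}

\section{Introduction}

We study steady waves at the surface of a three-dimensional ideal fluid of unit density, in irrotational motion under gravity $g \geq 0$ and surface tension $\sigma > 0$. In the frame of the wave, the fluid domain $\Omega$, its free surface $\Sigma$ and the velocity potential $\varphi$ satisfy
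\begin{equation}
\label{eq:WW}
\tag{WW}
\Delta \varphi = 0 \ \text{ in } \Omega, \qquad
\partial_n \varphi = 0 \ \text{ on } \Sigma, \qquad
\frac12 |\nabla \varphi|^2 + g z + \sigma H = Q \ \text{ on } \Sigma.
\end{equation}
Here $n = (n_x, n_y, n_z)$ is the unit normal pointing out of the fluid, $H = \dv_\Sigma n$, and $Q$ is a constant. The following conditions are understood to be part of~\eqref{eq:WW}. The surface and the function $\varphi - c x$ are $\lambda$-periodic in $x$ and $2d$-periodic in $y$. The integral of $z\, n_z$ over a period cell of $\Sigma$ vanishes, so that the mean level is zero. If the depth $h$ is finite, then $\partial_z \varphi = 0$ on the bottom $z = -h$. If $h = \infty$, then $\nabla \varphi \to (c,0,0)$ as $z \to -\infty$. All our waves are even in $y$. Hence they are also waves in the channel $0 < y < d$, with vertical walls that the surface meets at a right angle.

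A wave is \emph{overhanging} if $n_z < 0$ somewhere. It is \emph{truly three-dimensional} if no fixed non-zero vector is tangent to $\Sigma$ at every point.

The classical overhanging waves are those of Crapper~\cite{Cra}. Take $\lambda = 2\pi$ and $c = 1$. For $0 < A < 1$, $w = \alpha + i\beta$ with $\beta \leq 0$, and $\zeta = e^{-iw}$, set
\begin{equation}
\label{eq:Crapper}
Z_A(w) = w - \frac{4 i A \zeta}{1 + A\zeta} + i z_A^0, \qquad
Z_A'(w) = \Big( \frac{1 - A\zeta}{1 + A\zeta} \Big)^2, \qquad
\sigma_A = \frac{1 + A^2}{1 - A^2},
\end{equation}
where the real constant $z_A^0$ makes the mean level zero. The formulae $x + iz = Z_A(w)$ and $\varphi = \alpha$ define a solution to~\eqref{eq:WW} with $g = 0$, $h = \infty$, $\sigma = \sigma_A$ and $Q = 1/2$, which does not depend on $y$. Its profile $x_A(\alpha) + i z_A(\alpha) = Z_A(\alpha)$ overhangs if and only if $A > \sqrt2 - 1$. It is a simple curve if and only if $A < A_* \approx 0.4547$.

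The question we address is whether a steady wave can be both overhanging and truly three-dimensional. We show that it can, for every value of $g$, $\sigma$ and $h$.

\subsection{Physical motivation}

Steep ripples have rounded crests and narrow troughs. As their amplitude grows, the sides of a trough turn past the vertical, and finally meet and trap air. Crapper's formula describes this in two dimensions, and computations show that it persists under gravity~\cite{SV}. Proofs of persistence were given by Akers, Ambrose and Wright~\cite{AAW}, de Boeck~\cite{dB}, and C\'ordoba, Enciso and Grubic~\cite{CEG}, who also constructed touching waves. Without surface tension, overhanging waves have been obtained for flows with constant vorticity~\cite{HW, DDMW}. All these results are two-dimensional.

Much less is known in three dimensions, where conformal maps are not available (see the survey~\cite{Survey}). Doubly periodic waves of small amplitude were constructed in~\cite{RS, CN, BBM} with surface tension, in~\cite{IP} without it, and in~\cite{LSW} on Beltrami flows. In the last setting, Hilder, To and Wahl\'en~\cite{HTW} have recently continued the branches globally. Three-dimensional waves also arise by \emph{dimension breaking}, that is by transverse bifurcation from a two-dimensional wave. This has been proved for small solitary waves~\cite{GHS, GSW} and for small periodic waves~\cite{HaTW}. We know of no result showing that a truly three-dimensional steady wave overhangs.

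There is numerical evidence that such waves exist. Chen and Saffman~\cite{CS} investigated the three-dimensional stability and bifurcation of capillary waves. Akers and Reeger~\cite{AR} computed overturned three-dimensional waves in an approximate vortex sheet model, by continuation from planar ones. Our purpose is to establish this scenario for the full equations.

The strategy comes from the work of Aftalion, Gravejat and Sandier~\cite{AGS} on the Gross--Pitaevskii equation in a strip. They start from an explicit one-dimensional solution with exactly one negative eigenvalue. They analyse the zero transverse Fourier sector separately, and they use the width to turn the negative eigenvalue into a simple kernel in another sector. We let the Crapper wave play the part of their black soliton. The transverse frequency then no longer acts as a mere shift of the spectrum, and we replace the shift by a monotonicity property. The latter was used by Rousset and Tzvetkov~\cite{RT1, RT2} in their study of transverse instability.

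\subsection{Main result}

Let $\T = \R/2\pi\Z$, and let $\cH^r$ be the space of functions $\eta(\alpha,t)$ in $H^r(\T^2)$ that are even in each variable. Denote by $n_A(\alpha) \in \R^3$ the unit normal to the Crapper wave. For $\eta \in \cH^5$ small and $d > 0$, we write $\Sigma_A(\eta, d)$ for the surface parametrized by
$$
(\alpha, y) \mapsto \big( x_A(\alpha), y, z_A(\alpha) \big) + \eta \Big( \alpha, \frac{\pi y}{d} \Big) \, n_A(\alpha).
$$

\begin{theorem}
\label{thm:main}
There exist a width $d_A > 0$ and a non-zero even function $\xi_A \in C^\infty(\T)$, depending smoothly on $A \in (0,1)$, with the following property. Given a compact interval $K \subset (0, A_*)$, there exist $\varepsilon > 0$ and a smooth map
$$
(s, A, g, 1/h) \mapsto (\eta, Q, d) \in \cH^5 \times \R \times (0,\infty),
$$
defined for $|s| < \varepsilon$, $A \in K$, $0 \leq g < \varepsilon$ and $0 \leq 1/h < \varepsilon$, such that $\Sigma_A(\eta,d)$ is embedded and is the free surface of a classical solution to~\eqref{eq:WW} with $\lambda = 2\pi$, $c = 1$ and $\sigma = \sigma_A$.

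This wave is truly three-dimensional for $s \neq 0$, and independent of $y$ for $s = 0$. We have
\begin{equation}
\label{eq:expansion}
\eta = s\, \xi_A(\alpha) \cos t + \cO \Big( s^2 + g + \frac1h \Big) \ \text{ in } \cH^5, \qquad
d = d_A + \cO \Big( s^2 + g + \frac1h \Big).
\end{equation}

Moreover, there exists $\varepsilon' > 0$ such that any solution with the same $(A,g,h)$ and with surface $\Sigma_A(\eta,d)$, where $\|\eta\|_{\cH^5} + |Q - 1/2| + |d - d_A| < \varepsilon'$, either is independent of $y$ or belongs to this branch.
\end{theorem}

The amplitude $A$ is not assumed to be small, so the theorem covers the overhanging range. By scaling, the conditions on $g$ and $h$ only ask that the wavelength be short. In the next statement, a \emph{touching wave} is a solution whose fluid domain does not overlap itself, but whose surface is immersed and not embedded. The boundary conditions then hold on each sheet.

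\begin{corollary}
\label{cor:main}
Let $g \geq 0$, $\sigma > 0$ and $0 < h \leq \infty$ be arbitrary. There exists $\lambda_0 > 0$ such that, for every wavelength $0 < \lambda < \lambda_0$, problem~\eqref{eq:WW} has

\noindent $(i)$ a two-parameter family of truly three-dimensional overhanging waves with embedded surface,

\noindent $(ii)$ a truly three-dimensional overhanging wave that is a touching wave.

\noindent In addition, a channel of any given width carries waves as in $(i)$ with arbitrarily short wavelengths.
\end{corollary}

The critical width also has a dynamical meaning.

\begin{proposition}
\label{prop:unstable}
Let $0 < A < A_*$ and $0 < \mu < \pi/d_A$. The time-dependent water wave equations, linearized at the Crapper wave, have an exponentially growing solution that is $2\pi$-periodic in $x$ and proportional to $\cos(\mu y)$.
\end{proposition}

\begin{remarks}
\begin{enumerate}
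\item Repeating a wave in the $y$ direction gives branches at all the widths $k\, d_A$, $k \geq 1$. By Lemmas~\ref{lem:zero} and~\ref{lem:higher} below, these are the only widths at which the linearized problem in our symmetry class is not invertible.

\item Our waves have large amplitude, but their transverse modulation is small. We do not study the branches far from the bifurcation point, and we do not determine on which side of $d_A$ they lie.

\item We do not describe the contact set of the touching waves. In particular we do not prove that it consists of isolated points.

\item Surface tension is essential to the proof, since it makes the linearized operator Fredholm. We obtain nothing for pure gravity waves.
\end{enumerate}
\end{remarks}

\section{Sketch of the proofs}
\label{sec:sketch}

We first state the intermediate results, and then deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:main} from them.

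\subsection{Construction of the solutions}

In the construction, $K$ is any compact interval of $(0,1)$. We therefore allow the fluid to overlap itself for the moment, and return to embeddedness at the end. We write $\sigma = \sigma_A$, $\ell = \pi/d$, $t = \ell y$ and $\delta = 1/h$.

Set $Z_A' = e^{-\tau + i\theta}$ and $q = e^\tau$. Then $q$ is the speed of the fluid in the Crapper wave. It is bounded above and below by positive constants on $\Pi = \T \times (-\infty, 0)$. On $\beta = 0$, where primes denote derivatives in $\alpha$, we have $n_A = (-\sin\theta, 0, \cos\theta)$, the length element is $q^{-1} d\alpha$, and the curvature is $\kappa = -q\theta'$. From~\eqref{eq:Crapper} we compute
\begin{equation}
\label{eq:explicit}
\theta = 2 \arctan \frac{2A\sin\alpha}{1 - A^2}, \qquad
\cosh\tau + 1 = \frac{2(1 + A^2)^2}{|1 - A^2\zeta^2|^2},
\end{equation}
and
\begin{equation}
\label{eq:Bernoulli}
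\sigma\theta' = \frac{4A(1 + A^2)\cos\alpha}{|1 - A^2\zeta^2|^2} = \sinh\tau, \qquad \text{that is} \qquad \sigma\kappa = \frac{1 - q^2}{2}.
\end{equation}
The last identity is the Bernoulli condition in~\eqref{eq:WW}. If $a + ib$ is holomorphic in $\zeta$ in the unit disc and smooth up to the boundary, then on $\beta = 0$
\begin{equation}
\label{eq:conjugate}
a' = |D| b, \qquad b' = -|D| a,
\end{equation}
where $|D|$ is the Fourier multiplier with symbol $|k|$. In particular $\theta' = |D|\tau$.

We now move the problem to a fixed domain. Let $\chi$ be a smooth function equal to $1$ on $[-1/2, \infty)$ and to $0$ on $(-\infty, -1]$. For a large fixed number $M$, the map
$$
Y_A(w) = w + i z_A^0 - \chi(\beta + M) \frac{4iA\zeta}{1 + A\zeta}
$$
is a local diffeomorphism of the closed lower half-plane. It is a reparametrization of $Z_A$, which agrees with $Z_A$ near $\beta = 0$ and is a translation for $\beta \leq -M-1$. When $\eta$ is small in $\cH^5 \subset C^3$, the map
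\begin{equation}
\label{eq:X}
X(\alpha, t, \beta) = \Big( \Re Y_A, \frac{t}{\ell}, \Im Y_A \Big) + \chi(\beta)\, \eta(\alpha,t)\, n_A(\alpha)
\end{equation}
is a local diffeomorphism of the closed lower half-space, and it sends $\{\beta = 0\}$ onto $\Sigma_A(\eta,d)$. We look for the potential in the form $\varphi \circ X = \alpha + \phi$, where $\phi$ is periodic, odd in $\alpha$ and even in $t$. With $P = \det(DX) \, (DX^T DX)^{-1}$ and $\cD = \T^2 \times (-M-2, 0)$, we solve
\begin{equation}
\label{eq:potential}
\begin{cases}
\dv \big( P \nabla(\alpha + \phi) \big) = 0 & \text{in } \cD, \\
e_\beta \cdot P \nabla(\alpha + \phi) = 0 & \text{on } \beta = 0, \\
\partial_\beta \phi = \cG \phi & \text{on } \beta = -M-2.
\end{cases}
\end{equation}
The operator $\cG$ multiplies $\sin(k\alpha)\cos(jt)$, for $k \geq 1$ and $j \geq 0$, by
\begin{equation}
\label{eq:G}
\omega \tanh(h'\omega), \qquad \text{where} \quad \omega = (k^2 + j^2\ell^2)^{1/2}, \quad h' = \frac1\delta + z_A^0 - M - 2.
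\end{equation}
For $\delta \leq 0$ the hyperbolic tangent is replaced by $1$. The last line of~\eqref{eq:potential} says exactly that $\phi$ extends harmonically to the flat layer below $\cD$ and satisfies the condition at the bottom, or at infinite depth. What remains of~\eqref{eq:WW} is the equation $\cF = 0$, where
$$
\cF(\eta, Q; \ell, A, g, \delta) = \Big( \frac12 |\nabla\varphi|^2 + gz + \sigma_A H - Q, \ \int_{\T^2} z\, \partial_\alpha x \, d\alpha\, dt \Big).
$$
All the quantities in this formula are evaluated at $(x,y,z) = X(\alpha,t,0)$.

The linearization of $\cF$ involves one-variable operators. For $\mu \geq 0$ and $\xi \in H^1(\T)$, let $u \in H^1(\Pi)$ be the solution to
\begin{equation}
\label{eq:u}
-\Delta u + \mu^2 q^{-2} u = 0 \ \text{ in } \Pi, \qquad \partial_\beta u = (q\xi)' \ \text{ on } \beta = 0,
\end{equation}
and define
\begin{equation}
\label{eq:L}
T_\mu \xi = -\sigma q (q\xi')' + \sigma\mu^2 \xi - \frac{\kappa}{2}(1 + q^2)\xi, \qquad
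L_\mu \xi = T_\mu \xi + q^2\, \partial_\alpha u(\cdot, 0).
\end{equation}
For $\mu = 0$, the last term equals $-q^2 |D|(q\xi)$. The quadratic form of $L_\mu$ in $L^2(\T, q^{-1}d\alpha)$ is
\begin{equation}
\label{eq:B}
B_\mu(\xi) = \int_\T \Big( \sigma q (\xi')^2 + \Big( \sigma\mu^2 - \frac{\kappa}{2}(1 + q^2) \Big) \frac{\xi^2}{q} \Big) - E_\mu(\xi),
\end{equation}
where
\begin{equation}
\label{eq:E}
E_\mu(\xi) = \max_{v \in H^1(\Pi)} \bigg\{ 2\int_\T v(\cdot,0)\,(q\xi)' - \int_\Pi \big( |\nabla v|^2 + \mu^2 q^{-2} v^2 \big) \bigg\}.
\end{equation}
The maximum is attained at $v = u$. Since $0 \leq E_\mu(\xi) \leq E_0(\xi) \leq C \|\xi\|_{H^{1/2}}^2$, the operator $L_\mu$ is self-adjoint and bounded from below, with compact resolvent. It preserves parity, and its eigenfunctions are smooth by elliptic regularity.

\begin{lemma}
\label{lem:smooth}
Let $A \in K$, and let $\ell$ range over a compact subset of $(0,\infty)$. For $(\eta,\delta)$ close to $0$ in $\cH^5 \times \R$, problem~\eqref{eq:potential} has a unique solution $\phi \in H^5(\cD)$ with the above parities. The map $\cF$ is smooth in all its arguments, with values in $\cH^3 \times \R$, and it vanishes at $\eta = 0$, $Q = 1/2$, $g = \delta = 0$. At this point, its differential in $(\eta,Q)$ is the Fredholm operator of index zero
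\begin{equation}
\label{eq:DF}
(\eta, Q) \mapsto \Big( \cL_\ell \eta - Q, \ \int_{\T^2} \eta\, q^{-1} \Big), \qquad
\cL_\ell \big( \xi(\alpha) \cos jt \big) = (L_{j\ell}\, \xi) \cos jt.
\end{equation}
\end{lemma}

The zero Fourier sector is governed by $L_0$. The next lemma is the place where the explicit formula~\eqref{eq:Crapper} is used.

\begin{lemma}
\label{lem:zero}
For every $A \in (0,1)$, the kernel of $L_0$ is spanned by $\sin\theta$ and $\cos\theta$. The operator $L_0$ has exactly one negative eigenvalue, counted with multiplicity, and the corresponding eigenfunction is even.
\end{lemma}

The kernel comes from the horizontal and vertical translations. Symmetry rules out the first one. The unknown $Q$ and the condition on the mean level will take care of the second one, which is why the construction is uniform as $g \to 0$. In the other sectors, only the negative eigenvalue can produce a kernel.

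\begin{lemma}
\label{lem:higher}
For every $A \in (0,1)$, there exists $\ell_A > 0$ with the following properties. For $0 < \mu < \ell_A$, the operator $L_\mu$ has one negative eigenvalue and no kernel. For $\mu > \ell_A$, it is positive definite. For $\mu = \ell_A$, its kernel is spanned by an even function $\xi_A$ with $\int_\T \xi_A^2\, q^{-1} = 1$, and
\begin{equation}
\label{eq:transversal}
\partial_\mu B_\mu(\xi_A) \big|_{\mu = \ell_A} \geq 2\sigma\ell_A > 0.
\end{equation}
The sign of $\xi_A$ can be chosen so that $A \mapsto (\ell_A, \xi_A)$ is smooth with values in $\R \times H^5(\T)$.
\end{lemma}

We set $d_A = \pi/\ell_A$, and
$$
\Xi_A(\alpha,t) = \xi_A(\alpha)\cos t, \qquad
\langle \eta_1, \eta_2 \rangle_A = \frac1\pi \int_{\T^2} \eta_1 \eta_2\, q^{-1}.
$$
Then $\langle \Xi_A, \Xi_A \rangle_A = 1$, and $\cL_\ell$ is symmetric for this scalar product. We solve $\cF = 0$ up to a multiple of $\Xi_A$, through the system
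\begin{equation}
\label{eq:bordered}
\cF(\eta, Q; \ell, A, g, \delta) = (J\, \Xi_A, 0), \qquad \langle \eta, \Xi_A \rangle_A = s,
\end{equation}
in which the real number $J$ is an additional unknown.

\begin{proposition}
\label{prop:fixed}
There exist $r, r' > 0$ such that, for $A \in K$ and $|s| + |\ell - \ell_A| + |g| + |\delta| < r'$, system~\eqref{eq:bordered} has a unique solution with $\|\eta\|_{\cH^5} + |Q - 1/2| + |J| < r$. This solution is smooth in $(s,\ell,A,g,\delta)$. For $s = 0$, the function $\eta$ does not depend on $t$. For $s = g = \delta = 0$, the solution is $(0, 1/2, 0)$.
\end{proposition}

\begin{lemma}
\label{lem:J}
We have $J = s\, \cJ(s, \ell, A, g, \delta)$, where $\cJ$ is smooth and even in $s$. At the point $(0, \ell_A, A, 0, 0)$,
$$
\partial_s \eta = \Xi_A, \qquad \cJ = 0, \qquad \partial_\ell \cJ > 0.
$$
\end{lemma}

\subsection{End of the proof of Theorem~\ref{thm:main}}
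\label{sub:end}

We conclude as in the theorem of Crandall and Rabinowitz~\cite{CR}. By Lemma~\ref{lem:J}, the implicit function theorem and the compactness of $K$, for $A \in K$ and $|s|, |g|, |\delta| < \varepsilon$ the equation $\cJ = 0$ has a unique solution $\ell(s,A,g,\delta)$ in a fixed neighbourhood of $\ell_A$. This solution is smooth and even in $s$, and it equals $\ell_A$ for $s = g = \delta = 0$. Hence
$$
\ell = \ell_A + \cO(s^2 + |g| + |\delta|).
$$
The corresponding pair $(\eta,Q)$ solves $\cF = 0$, and Taylor's formula gives~\eqref{eq:expansion}. The surface is of class $C^3$, and so is $\phi$, since $H^5(\cD) \subset C^3(\overline{\cD})$.

Conversely, consider a solution as in the last statement of the theorem. Its potential is determined by its surface up to a constant, so $(\eta,Q)$ solves~\eqref{eq:bordered} with $J = 0$ and $s = \langle \eta, \Xi_A \rangle_A$. If $\varepsilon'$ is small, then it is the solution of Proposition~\ref{prop:fixed}, and $s\cJ = 0$. Either $s = 0$ and the wave is independent of $y$, or $\ell = \ell(s,A,g,\delta)$.

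Next let $s \neq 0$. On $\beta = 0$, the normal to the surface is a positive multiple of
\begin{equation}
\label{eq:normal}
\partial_\alpha X \times \partial_t X = \Big( -\frac{\partial_\alpha z}{\ell}, \ -(q^{-1} - \theta'\eta)\, \partial_t \eta, \ \frac{\partial_\alpha x}{\ell} \Big).
\end{equation}
For $\varepsilon$ small, none of these three functions vanishes identically. Indeed $z$ is close to the non-constant function $z_A$, we have $\langle \eta, \Xi_A \rangle_A \neq 0$, and $\partial_\alpha x$ has mean value $1$. Their parities in $(\alpha,t)$ are pairwise different, so they are linearly independent. Hence the wave is truly three-dimensional.

Everything so far holds for any compact interval $K \subset (0,1)$. We turn to embeddedness, and begin with the Crapper profile
$$
x_A(\alpha) = \alpha - \frac{4\sin\alpha}{A + A^{-1} + 2\cos\alpha}, \qquad
z_A(\alpha) = z_A^0 - 2 + \frac{2(1 - A^2)}{1 + 2A\cos\alpha + A^2}.
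$$
On $(0,\pi)$, the function $z_A$ is strictly increasing and $x_A < \pi$. By symmetry, the profile is therefore simple if and only if $x_A > 0$ on $(0,\pi)$. This condition is open in $A$ because $x_A'(0) > 0$. Moreover $x_A(\alpha)$ decreases with $A$ for $0 < \alpha < \pi$. So the condition holds exactly on an interval $(0, A_*)$. By~\eqref{eq:explicit}, the maximum of $|\theta|$ is $\theta(\pi/2) = 4\arctan A$. Thus $x_A$ is strictly increasing when $A \leq \tan(\pi/8) = \sqrt2 - 1$. On the other hand, $x_{1/2}(\pi/2) = \pi/2 - 8/5 < 0$. It follows that
\begin{equation}
\label{eq:Astar}
\sqrt2 - 1 < A_* < \frac12.
\end{equation}

Embeddings of the period cell form an open set in the $C^1$ topology. If $K \subset (0,A_*)$ and $\varepsilon$ is small, the surfaces $\Sigma_A(\eta,d)$ are therefore embedded. It remains to check the following claim.
\begin{equation}
\label{eq:claim}
\text{If $X$ is injective on $\{\beta = 0\}$, then it is injective on $\{\beta \leq 0\}$.}
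\end{equation}
To prove it, take the quotient by the periods. Then $X$ is a proper local diffeomorphism from $\T^2 \times (-\infty,0]$ to the product of a torus and a line. The complement of the connected embedded surface $\Sigma$ has at most two components. The number of preimages of a point is constant on each of them. It equals $0$ for large $z$, and $1$ for very negative $z$. Hence it never exceeds $1$ outside $\Sigma$. If two distinct points had the same image, one of them would be an interior point, and then a non-empty open set of points would have two preimages. This is impossible, and~\eqref{eq:claim} follows. The potential is thus a well-defined function on the fluid domain, and Theorem~\ref{thm:main} is proved. \qed

\subsection{Proof of Corollary~\ref{cor:main}}

Let $g$, $\sigma$ and $h$ now be the given physical parameters, and set $L = \lambda/(2\pi)$. Take a solution with period $2\pi$, speed $1$, surface tension $\sigma_A$, and gravity and inverse depth
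\begin{equation}
\label{eq:scaling}
\hat g = \frac{g\, \sigma_A L^2}{\sigma}, \qquad \hat\delta = \frac{L}{h}.
\end{equation}
Multiplying lengths by $L$ and velocities by $c = (\sigma/(\sigma_A L))^{1/2}$ gives a solution with wavelength $\lambda$ and parameters $g$, $\sigma$, $h$. Both numbers in~\eqref{eq:scaling} tend to $0$ with $\lambda$, uniformly for $A \in K$.

By~\eqref{eq:Astar}, we can fix $\sqrt2 - 1 < A_0 < A_1 < A_*$, and apply the construction with $K = [A_0, 1/2]$. For $A \in K$ we have $\pi/2 < 4\arctan A < \pi$, so $x_A'(\pi/2) < 0$. By~\eqref{eq:normal}, all the waves overhang when $\varepsilon$ is small. We may also assume that they are embedded for $A \in [A_0,A_1]$, and that $x(\pi/2, t) < 0$ for $A = 1/2$. Choose $\lambda_0$ so that $\hat g, \hat\delta < \varepsilon$ for $\lambda < \lambda_0$ and $A \in K$. The parameters $A \in [A_0, A_1]$ and $0 < s < \varepsilon$ then give $(i)$.

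For $(ii)$, fix $\lambda < \lambda_0$ and $0 < s < \varepsilon$, and let $A$ increase from $A_0$ to $1/2$. Denote the corresponding maps~\eqref{eq:X} by $X_A$. They depend continuously on $A$ in the $C^1$ topology. For $A = 1/2$, we have $x(\pi/2,t) < 0$ and $x(\pi,t) = \pi$, so $x(\alpha,t) = 0$ for some $\alpha \in (\pi/2,\pi)$. By symmetry, $X_A(\alpha,t,0) = X_A(-\alpha,t,0)$. Since embeddedness is an open condition, there is a first value $\bar A \in (A_0, 1/2]$ for which the surface is not embedded.

By~\eqref{eq:claim}, the map $X_A$ is injective for $A < \bar A$. Suppose that two distinct interior points had the same image under $X_{\bar A}$. As $X_{\bar A}$ is a local diffeomorphism, the images of two small disjoint balls around these points would still meet for $A$ close to $\bar A$, a contradiction. So $X_{\bar A}$ is injective on $\{\beta < 0\}$, and the wave with parameter $\bar A$ is a touching wave.

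Finally, fix $A = A_0$ and $0 < s < \varepsilon$. The physical width $L d$ is a positive continuous function of $\lambda \in (0,\lambda_0)$, and it tends to $0$ with $\lambda$. Given a width $W > 0$, it takes the value $W/k$ for every large integer $k$. The corresponding waves are even and $2W$-periodic in $y$, so they fit the channel $0 < y < W$. Their wavelengths tend to $0$ as $k \to \infty$. \qed

\subsection{Outline of the paper}

Section~\ref{sec:zero} contains the proof of Lemma~\ref{lem:zero}. Section~\ref{sec:higher} treats the non-zero transverse frequencies, with the proofs of Lemma~\ref{lem:higher} and Proposition~\ref{prop:unstable}. Lemma~\ref{lem:smooth} and Proposition~\ref{prop:fixed} are proved in Section~\ref{sec:fixed}, and Lemma~\ref{lem:J} in Section~\ref{sec:diff}. The proof of Lemma~\ref{lem:smooth} does not use the other results.

\section{Analysis in the zero Fourier sector}
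\label{sec:zero}

The proof of Lemma~\ref{lem:zero} has four steps. The non-degeneracy in Step~\ref{S:kernel} is known, and so is the idea of proving it through a recurrence for Fourier coefficients. Both are due to Okamoto and Sh\=oji~\cite{OS} (see also~\cite{AAW, CEG}). We include a short proof in our setting.

\begin{step}
\label{S:identity}
Let $V$ be holomorphic in $\zeta$ in the unit disc and smooth up to the boundary. On $\beta = 0$, set
$$
\xi = q^{-1} \Im \frac{V}{Z_A'}, \qquad f = -\Re \frac{V'}{Z_A'},
$$
where $V' = dV/dw$. Then $f$ has mean value zero, and
\begin{equation}
\label{eq:identity}
L_0 \xi = q \big( f \cosh\tau - \sigma |D| f \big), \qquad \int_\T f q^{-1} = \int_\T \theta' \xi.
\end{equation}
Every smooth real function $\xi$ on $\T$ is obtained in this way.
\end{step}

Geometrically, $V$ is a variation of the conformal map, $\xi$ is its normal component, and $f$ is the variation of $\tau$. The last assertion follows by taking $V/Z_A'$ to be a holomorphic function with imaginary part $q\xi$ on the boundary. Since $V' = -i\zeta\, dV/d\zeta$ vanishes at $\zeta = 0$, the mean value of $f$ is zero.

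Write $V/Z_A' = a + iq\xi$ and $V'/Z_A' = -f + ip$ on $\beta = 0$. Differentiating the first relation, and using $Z_A''/Z_A' = -\tau' + i\theta'$, we find
$$
f = -a' + a\tau' + q\theta'\xi, \qquad p = q\xi' + a\theta'.
$$
The first formula reads $f q^{-1} = -(a q^{-1})' + \theta'\xi$, which gives the second identity in~\eqref{eq:identity}. By~\eqref{eq:conjugate}, we have $a' = |D|(q\xi)$ and $p' = |D|f$. By~\eqref{eq:Bernoulli}, we have $\sigma\theta' = \sinh\tau$ and $\sigma\theta'' = \tau'\cosh\tau$. Therefore
\begin{align*}
f\cosh\tau - \sigma|D|f
&= -(\cosh\tau + \sinh\tau)\, a' + q\theta'\xi\cosh\tau - \sigma(q\xi')' \\
&= -q|D|(q\xi) - \kappa\, \xi \cosh\tau - \sigma(q\xi')'.
\end{align*}
We multiply by $q$ and use $q\cosh\tau = (1 + q^2)/2$ to obtain the first identity.

\begin{step}
\label{S:kernel}
The kernel of $L_0$ is spanned by $\sin\theta$ and $\cos\theta$.
\end{step}

When $V$ is a constant, we have $f = 0$, and $\xi$ is an arbitrary linear combination of $\sin\theta$ and $\cos\theta$. These two independent functions thus belong to the kernel.

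Conversely, let $L_0\xi = 0$, and take $V$ and $f$ as in Step~\ref{S:identity}. Set $b = A^2$ and $\gamma = 1/\sigma = (1-b)/(1+b)$. By~\eqref{eq:explicit} and~\eqref{eq:identity},
$$
(1 + b^2 - 2b\cos 2\alpha)\, (|D| + \gamma) f = 2(1 - b^2) f.
$$
With $m_k = |k| + \gamma$, the Fourier coefficients of $f$ satisfy
\begin{equation}
\label{eq:recurrence}
(1 + b^2)\, m_k f_k - b\, m_{k-2} f_{k-2} - b\, m_{k+2} f_{k+2} = 2(1 - b^2) f_k.
\end{equation}
For $k \geq 2$, we have $m_{k \pm 2} = m_k \pm 2$, and~\eqref{eq:recurrence} becomes
$$
m_{k-2} (f_k - b f_{k-2}) = b\, m_{k+2} (f_{k+2} - b f_k).
$$
The numbers $e_k = m_{k-2}\, m_k (f_k - b f_{k-2})$ therefore satisfy $e_k = b\, e_{k+2}$. They are bounded because $f$ is smooth. Since $b < 1$, they all vanish, and $f_k = b f_{k-2}$ for $k \geq 2$.

Equation~\eqref{eq:recurrence} for $k = 1$ now reduces to $(m_1 - 2) f_1 = b\, m_1 f_{-1}$. As $m_1 = 2/(1+b)$, we have $m_1 - 2 = -b\, m_1$, so that $f_{-1} = -f_1$. The function $f$ is real and $f_0 = 0$. Hence $f$ is determined by the purely imaginary number $f_1$, and the possible functions $f$ form a space of dimension at most one.

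The choice $V = Z_A'$ gives $\xi = 0$ and $f = \tau' \neq 0$, so this space is spanned by $\tau'$. Subtracting a real multiple of $Z_A'$ from $V$, which does not change $\xi$, we may assume that $f = 0$. The holomorphic function $V'/Z_A'$ then has zero real part on the boundary and vanishes at $\zeta = 0$. It is identically zero, so $V$ is constant.

\begin{step}
\label{S:negative}
The form $B_0$ is negative at some even function.
\end{step}

Take $V = \partial_A Z_A$. Then $\xi$ is even and $f = \partial_A \tau$. Differentiating the equation $\sigma_A |D|\tau = \sinh\tau$ with respect to $A$ gives
$$
f\cosh\tau - \sigma|D|f = (\partial_A \sigma_A)\, \theta'.
$$
Using both identities in~\eqref{eq:identity}, we obtain
$$
B_0(\xi) = (\partial_A\sigma_A) \int_\T \theta'\xi = (\partial_A\sigma_A) \int_\T f q^{-1} = -(\partial_A\sigma_A)\, \frac{d}{dA} \int_\T q^{-1}.
$$
On the other hand $q^{-1} = |1 + 2\sum_{k \geq 1} (-A\zeta)^k|^2$, so the Parseval formula yields
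$$
\int_\T q^{-1} = 2\pi \Big( 1 + \frac{4A^2}{1 - A^2} \Big).
$$
This quantity and $\sigma_A$ both have positive derivatives on $(0,1)$. Hence $B_0(\xi) < 0$.

\begin{step}
Conclusion.
\end{step}

Let $\Lambda_1(A) \leq \Lambda_2(A) \leq \cdots$ be the eigenvalues of $L_0$. The form $B_0$ on $H^1(\T)$ and the weight $q^{-1}$ depend continuously on $A \in [0,1)$. By the min-max principle, so do the eigenvalues. For $A = 0$, we have $L_0 = |D|^2 - |D|$, so that $\Lambda_4(0) = 2$. Let $S$ be the set of $A \in (0,1)$ for which
$$
\Lambda_1(A) < 0 = \Lambda_2(A) = \Lambda_3(A) < \Lambda_4(A).
$$
For every $A \in (0,1)$, Step~\ref{S:negative} gives $\Lambda_1(A) < 0$, and Step~\ref{S:kernel} shows that $0$ is an eigenvalue of multiplicity exactly two. It follows that $A \in S$ if and only if $\Lambda_4(A) > 0$, and also if and only if $\Lambda_2(A) = \Lambda_3(A) = 0$. By the first description, $S$ is open and contains all small $A > 0$. By the second one, it is closed in $(0,1)$. Hence $S = (0,1)$.

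By Step~\ref{S:negative}, the restriction of $L_0$ to even functions has a negative eigenvalue, which must be $\Lambda_1(A)$. This proves Lemma~\ref{lem:zero}. \qed

\section{Analysis in the higher Fourier sectors}
\label{sec:higher}

\subsection{Proof of Lemma~\ref{lem:higher}}

By~\eqref{eq:E}, the quantity $E_\mu(\xi)$ is non-increasing in $\mu$. Thus
\begin{equation}
\label{eq:monotone}
B_\mu(\xi) \geq B_{\mu_0}(\xi) + \sigma(\mu^2 - \mu_0^2) \int_\T \xi^2 q^{-1}, \qquad \text{for } \mu \geq \mu_0 \geq 0.
\end{equation}
Let $\mu > 0$. Lemma~\ref{lem:zero} and the min-max principle show that $L_\mu \geq \sigma\mu^2$ on odd functions, and that the second eigenvalue of $L_\mu$ on even functions is at least $\sigma\mu^2$. Only the lowest even eigenvalue, which we call $\Lambda(\mu)$, can be non-positive.

When $\xi$ is even, the solution to~\eqref{eq:u} is odd in $\alpha$. On odd functions the Dirichlet integral controls the norm of $H^1(\Pi)$, by the Poincar\'e inequality in $\alpha$. Hence the solution operator of~\eqref{eq:u}, and the form $B_\mu$ on even functions, depend smoothly on $\mu$ up to $\mu = 0$. In particular $\Lambda$ is continuous on $[0,\infty)$. It is negative at $0$ by Lemma~\ref{lem:zero}. It is strictly increasing and tends to $+\infty$ by~\eqref{eq:monotone}. So it has a unique zero $\ell_A > 0$, and the kernel of $L_{\ell_A}$ is one-dimensional. Inequality~\eqref{eq:transversal} follows by differentiating~\eqref{eq:monotone} at $\mu = \mu_0 = \ell_A$.

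It remains to prove the smoothness in $A$. Lemma~\ref{lem:smooth}, restricted to the sector $j = 1$, shows that $L_\mu$ is a Fredholm operator of index zero between the even functions of $H^5(\T)$ and those of $H^3(\T)$, and that it is smooth in $(\mu,A)$. Consider the map
$$
(\xi,\mu) \mapsto \Big( L_\mu \xi, \ \int_\T \xi^2 q^{-1} - 1 \Big).
$$
Suppose that $(\dot\xi,\dot\mu)$ is in the kernel of its differential at $(\xi_A,\ell_A)$. Pairing the first component with $\xi_A$ and using~\eqref{eq:transversal} gives $\dot\mu = 0$. Then $\dot\xi$ is a multiple of $\xi_A$, and the second component forces $\dot\xi = 0$. Having index zero, the differential is invertible. The implicit function theorem now gives the smoothness locally in $A$. Since the normalized kernel element is unique up to sign, the local branches patch together on the interval $(0,1)$. \qed

\subsection{Proof of Proposition~\ref{prop:unstable}}

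This is an instance of the mechanism described in~\cite{RT1}. In the time-dependent problem, the normal velocity of the surface equals $\partial_n\varphi$, and the time derivative of $\varphi$ is added to the Bernoulli condition. Consider a normal displacement $\xi$ and a perturbation $u$ of the potential, both multiplied by $\cos(\mu y)$ and by an exponential in time with rate $\nu$. By the variation formulae of Subsection~\ref{sub:smooth}, the linearized equations are the first equation in~\eqref{eq:u}, together with
$$
q\, \partial_\beta u = \nu\xi + q(q\xi)', \qquad \nu u + q^2 \partial_\alpha u + T_\mu \xi = 0, \qquad \text{on } \beta = 0.
$$
Let $N$ be the Neumann-to-Dirichlet operator of $-\Delta + \mu^2 q^{-2}$ in $\Pi$. For $\mu > 0$, it is a positive symmetric isomorphism from $H^{-1/2}(\T)$ to $H^{1/2}(\T)$. The system is equivalent to
$$
R(\nu)\xi := q^{-1} T_\mu \xi + (\nu q^{-1} + q\partial_\alpha)\, N \big( \nu q^{-1}\xi + (q\xi)' \big) = 0.
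$$
The operator $R(\nu) : H^1(\T) \to H^{-1}(\T)$ is a compact perturbation of the coercive operator $R_* = -\sigma\partial_\alpha q\, \partial_\alpha + 1$. For real $\nu$ and $\xi$,
$$
\int_\T \xi\, R(\nu)\xi = B_\mu(\xi) + \nu^2 \int_\T q^{-1}\xi \, N(q^{-1}\xi).
$$
The last integral controls $\|\xi\|_{H^{-1/2}}^2$. By interpolation, $R(\nu)$ is coercive on $H^1(\T)$ for large $\nu$. The segment joining it to $R_*$ then consists of invertible operators, so the Leray--Schauder index of $R_*^{-1}R(\nu)$ is $+1$. For $\nu = 0$ and $0 < \mu < \ell_A$, Lemma~\ref{lem:higher} shows that this index is $-1$. Hence $R(\nu)$ has a non-trivial kernel for some $\nu > 0$. \qed

\section{Fixed point argument}
\label{sec:fixed}

\subsection{Proof of Lemma~\ref{lem:smooth}}
\label{sub:smooth}

The space $H^4(\cD)$ is an algebra, so the matrix $P$ is a smooth function of $(\eta,\ell,A)$ with values in $H^4(\cD)$. In~\eqref{eq:G} we have $\omega \geq 1$. Consequently every derivative of the symbol with respect to $(\ell,A,\delta)$ is continuous across $\delta = 0$, and is bounded by a constant multiple of $k + j$. The operator $\cG : H^{9/2} \to H^{7/2}$ therefore depends smoothly on these parameters. The same is then true of the linear operator
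\begin{equation}
\label{eq:elliptic}
\phi \mapsto \Big( \dv(P\nabla\phi), \ e_\beta \cdot P\nabla\phi \big|_{\beta = 0}, \ (\partial_\beta\phi - \cG\phi) \big|_{\beta = -M-2} \Big),
\end{equation}
from $H^5(\cD)$ to $H^3(\cD) \times H^{7/2}(\T^2) \times H^{7/2}(\T^2)$. Here all functions are odd in $\alpha$ and even in $t$.

For $\eta = 0$, the operator~\eqref{eq:elliptic} is an isomorphism. Indeed, the associated bilinear form
$$
\int_\cD P\nabla\phi \cdot \nabla\psi + \frac1\ell \int_{\beta = -M-2} (\cG\phi)\, \psi
$$
is continuous on $H^1(\cD)$. It is coercive on functions that are odd in $\alpha$, because $\cG \geq 0$. The Lax--Milgram theorem gives a unique weak solution. The matrix $P$ is smooth and $\cG$ commutes with horizontal translations, so horizontal difference quotients give the tangential regularity. The equation then gives the remaining derivatives.

It follows that~\eqref{eq:elliptic} is an isomorphism for small $\eta$, and that the solution $\phi \in H^5(\cD)$ to~\eqref{eq:potential} is smooth in $(\eta,\ell,A,\delta)$. The trace of $|\nabla\varphi|^2$ is thus smooth with values in $H^{7/2}(\T^2)$. The curvature $H$ is smooth with values in the algebra $H^3(\T^2)$. Both are even in $\alpha$ and $t$, so $\cF$ is smooth as stated. For $\eta = 0$ and $\delta = 0$, the potential is that of the Crapper wave, by uniqueness. Hence $\cF = 0$ for $Q = 1/2$ and $g = 0$, by~\eqref{eq:Bernoulli}.

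We now compute the differential at this point, in a direction $\eta$. Let $\dot\varphi$ be the Eulerian variation of the potential, that is the variation of $\phi$ minus $\chi \eta\, n_A \cdot \nabla\varphi$. It belongs to $H^5(\cD)$, with norm at most $C\|\eta\|_{\cH^5}$. It is odd in $\alpha$, harmonic, and decays at infinite depth. For any periodic test function $\psi$ vanishing at large depth, the integral of $\nabla\varphi \cdot \nabla\psi$ over a period cell of the fluid is zero. Differentiating this identity with respect to the domain gives
$$
\int_\Omega \nabla\dot\varphi \cdot \nabla\psi + \int_\Sigma \eta\, \nabla\varphi \cdot \nabla\psi = 0, \qquad \text{that is} \qquad \partial_n\dot\varphi = \dv_\Sigma(\eta\nabla\varphi).
$$
We express this in the conformal variables of $Z_A$. On the surface, the normal derivative is $q\partial_\beta$ and the derivative along the profile is $q\partial_\alpha$. The velocity is tangent to the profile, with magnitude $q$. So the boundary condition reads $\partial_\beta\dot\varphi = \partial_\alpha(q\eta)$. When $\eta = \xi(\alpha)\cos jt$, we obtain $\dot\varphi = u\cos jt$, where $u$ solves~\eqref{eq:u} with $\mu = j\ell$.

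Since $\partial_\beta\tau = \theta'$ on $\beta = 0$, we have $\partial_n(q^2/2) = q^3\theta' = -\kappa q^2$. The variation of $|\nabla\varphi|^2/2$ on the surface is therefore
$$
q^2 \partial_\alpha\dot\varphi - \kappa q^2\eta.
$$
The classical formula for the variation of the mean curvature gives
$$
\dot H = -\Delta_\Sigma\eta - \kappa^2\eta, \qquad \Delta_\Sigma = q\partial_\alpha q\partial_\alpha + \ell^2\partial_t^2.
$$
By~\eqref{eq:Bernoulli}, we have $\sigma\kappa^2 + \kappa q^2 = \kappa(1 + q^2)/2$. Adding the two variations thus yields the operator in~\eqref{eq:L}. After an integration by parts, the variation of the second component of $\cF$ is
$$
\int_{\T^2} \eta\, (x_A'\cos\theta + z_A'\sin\theta) = \int_{\T^2} \eta\, q^{-1}.
$$
This proves~\eqref{eq:DF}. Finally, $1 - \sigma\Delta_\Sigma$ is an isomorphism from $\cH^5$ to $\cH^3$. Its difference with $\cL_\ell$ is bounded from $\cH^5$ to $\cH^{7/2}$, hence compact with values in $\cH^3$. So~\eqref{eq:DF} is Fredholm of index zero. \qed

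\subsection{Proof of Proposition~\ref{prop:fixed}}

Write~\eqref{eq:bordered} as $\Phi(U) = 0$, with $U = (\eta, Q - 1/2, J)$. For $s = g = \delta = 0$ and any $\ell$, we have $\Phi(0) = 0$. When moreover $\ell = \ell_A$, the differential of $\Phi$ at $0$ is
$$
\mathcal{M}_A(\eta, Q, J) = \Big( \cL_{\ell_A}\eta - Q - J\,\Xi_A, \ \int_{\T^2} \eta\, q^{-1}, \ \langle \eta, \Xi_A \rangle_A \Big).
$$
By Lemma~\ref{lem:smooth}, this is a Fredholm operator of index zero from $\cH^5 \times \R^2$ to $\cH^3 \times \R^2$. We check that it is injective. Let $(\eta,Q,J)$ be in its kernel, with $\eta = \sum_{j \geq 0} \eta_j(\alpha)\cos jt$.

In the zero sector, we have $L_0\eta_0 = Q$ and $\int_\T \eta_0\, q^{-1} = 0$. Note that
$$
\int_\T q^{-1}\cos\theta = \int_\T x_A' = 2\pi.
$$
Pairing the equation with the kernel element $\cos\theta$ therefore gives $Q = 0$. Since $\eta_0$ is even, Lemma~\ref{lem:zero} shows that it is a multiple of $\cos\theta$. The integral condition then forces $\eta_0 = 0$.

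In the sector $j = 1$, we have $L_{\ell_A}\eta_1 = J\xi_A$. Pairing with $\xi_A$ gives $J = 0$. So $\eta_1$ is a multiple of $\xi_A$, and it vanishes because $\langle \eta, \Xi_A \rangle_A = 0$. In the sectors $j \geq 2$, the operator $L_{j\ell_A}$ is positive definite by Lemma~\ref{lem:higher}, so $\eta_j = 0$.

Hence $\mathcal{M}_A$ is invertible. It depends smoothly on $A$, so its inverse is bounded uniformly on $K$. If $r$ is small, and $r'$ is small with respect to $r$, then the map $U \mapsto U - \mathcal{M}_A^{-1}\Phi(U)$ is a contraction from the closed ball of radius $r$ into the open one. It has a unique fixed point, which is smooth in the parameters. For $s = g = \delta = 0$, this fixed point is $U = 0$.

Finally, suppose that $s = 0$. If $\eta$ does not depend on $t$, then neither does $\cF(\eta,Q)$. The contraction therefore preserves the closed subspace on which $\partial_t\eta = 0$ and $J = 0$, and the fixed point lies in it. \qed

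\section{Differentiability properties}
\label{sec:diff}

It remains to prove Lemma~\ref{lem:J}. The translation $t \mapsto t + \pi$ is an isometry of the spaces $\cH^r$. It commutes with $\cF$ and changes $\Xi_A$ into $-\Xi_A$. So if $(\eta,Q,J)$ solves~\eqref{eq:bordered} for the value $s$, then $(\eta(\cdot, \cdot + \pi), Q, -J)$ solves it for the value $-s$. By uniqueness, $J$ is odd in $s$. Hence $J = s\cJ$, where
$$
\cJ(s,\ell,A,g,\delta) = \int_0^1 \partial_s J(\rho s, \ell, A, g, \delta)\, d\rho
$$
is smooth and even in $s$.

Now let $s = g = \delta = 0$. The solution is then $(0,1/2,0)$ for every $\ell$ close to $\ell_A$. Denote by $\dot\eta(\ell)$ and $\dot Q(\ell)$ the derivatives of $\eta$ and $Q$ with respect to $s$. Differentiating~\eqref{eq:bordered} gives
$$
\cL_\ell\, \dot\eta - \dot Q = \cJ\, \Xi_A, \qquad \int_{\T^2} \dot\eta\, q^{-1} = 0, \qquad \langle \dot\eta, \Xi_A \rangle_A = 1.
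$$
For $\ell = \ell_A$, the triple $(\dot\eta, \dot Q, \cJ) = (\Xi_A, 0, 0)$ solves this system. It is the only solution, since $\mathcal{M}_A$ is invertible. For general $\ell$, we pair the first equation with $\Xi_A$ and use the symmetry of $\cL_\ell$ to get
$$
\cJ(0,\ell,A,0,0) = \langle \cL_\ell\, \Xi_A, \dot\eta(\ell) \rangle_A.
$$
We differentiate this identity at $\ell = \ell_A$. Since $\cL_{\ell_A}\Xi_A = 0$ and $\dot\eta(\ell_A) = \Xi_A$, we obtain
$$
\partial_\ell \cJ(0,\ell_A,A,0,0) = \partial_\mu B_\mu(\xi_A) \big|_{\mu = \ell_A}.
$$
This number is positive by~\eqref{eq:transversal}, and Lemma~\ref{lem:J} follows. \qed

\end{document}
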